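\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\kb}{\overline{k}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\La}{\Lambda}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Purity and positivity of the number of orbits]{Purity and positivity of the number of orbits of a reductive group over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $G$ act on a variety $X$ over $\mathbb F_q$, in good characteristic. We prove that if all fixed loci $X^g$ have pure cohomology, then the zeta function counting the $G(\mathbb F_{q^r})$-orbits on $X(\mathbb F_{q^r})$ has only zeros of odd weight and poles of even weight. The positivity conjectured by Kac for quivers is thereby extended to arbitrary representations. In particular, the polynomials that count tensors, algebras, hypersurfaces or multisets of the projective line up to equivalence have nonnegative integer coefficients on the residue class $q\equiv1$.
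\end{abstract}

\maketitle

\section*{Introduction}

Many classification problems over a finite field $k=\mathbb F_q$ ask for the orbits of a linear group on the rational points of a variety. Families of points of a projective space, hypersurfaces, linear codes, tensors and algebras are all classified in this way. A list of the orbits is usually out of reach, but their number is given by the Cauchy--Frobenius formula. If $G$ acts on $X$ and $k_r$ is the extension of degree $r$ of $k$, then
\begin{equation}\label{cf}
b_r:=|G(k_r)\backslash X(k_r)|=\frac1{|G(k_r)|}\sum_{g\in G(k_r)}|X^g(k_r)|.
\end{equation}

Mart\'i and Nart \cite{mn} evaluated this sum for $\PGL_{N+1}$ acting on the rational $n$-sets and $n$-multisets of $\PP^N$. For $N\le2$ they found that the numbers of orbits $t_N(n)$, $\overline t_N(n)$ are given on residue classes by polynomials in $q$ with integer coefficients, and they asked whether this is a general phenomenon. Behind this lies the question of what kind of function of $q$ a number of orbits can be.

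The terms of (\ref{cf}) involve denominators and coefficients of both signs, and yet the totals often look like Poincar\'e polynomials. For instance, the formulas of \cite{mn} give
$$
\overline t_1(6)=q^3+2q^2+5q+21,\qquad\mbox{if }q\equiv1\pmod{60}.
$$
A second example is the number of two-dimensional, not necessarily associative, $k$-algebras. In characteristic greater than $3$ it is $q^4+q^3+4q^2+4q+7$ \cite{ps}. The aim of this paper is to explain these signs.

Higman \cite{hi} proved that the number of orbits of a product of general linear groups on the vectors, or on the subspaces, of any representation is a polynomial on residue classes. His method gives no control over the signs. For representations of quivers, Kac \cite{kac} conjectured that the polynomial counting absolutely indecomposable objects has nonnegative coefficients. Crawley-Boevey and Van den Bergh \cite{cbv} proved this for indivisible dimension vectors, and Hausel, Letellier and Rodriguez-Villegas \cite{hlv} proved it in general; see \cite{dav,dgt} for other proofs. Letellier \cite{let} obtained related results for unipotent characters of $\GL_n$, and Jakob and Yun \cite{jy} counted absolutely indecomposable $G$-bundles on a curve in cohomological terms. We know of no earlier positivity theorem for the orbits on an arbitrary representation.

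Call a variety $Z$ \emph{pure} if $H^j_c(Z)$ is pure of weight $j$ for all $j$. Our main result (Theorem \ref{main}) is that the average (\ref{cf}) preserves purity. Let $G$ be connected and reductive, let the characteristic be good for $G$ (this is no restriction in type $A$), and suppose that $X^g$ is pure for all $g\in G(\kb)$. Then
\begin{equation}\label{zeta}
\exp\Big(\sum_{r\ge1}b_r\frac{x^r}r\Big)=\prod_jP_j(x)^{(-1)^{j+1}},
\end{equation}
a finite product in which the reciprocal roots of the polynomial $P_j$ have absolute value $q^{j/2}$. Thus the set of orbits satisfies the Riemann hypothesis in the same form as a smooth projective variety, although it is not a variety in general. The essential point of (\ref{zeta}) is that the parity of the weight determines the sign of the exponent.

The hypothesis holds for every representation of $G$, since the fixed loci are vector spaces, and for every Grassmannian or flag variety of a representation. It follows that Higman's polynomials have nonnegative integer coefficients on the class $q\equiv1$, and that these dominate the coefficients on all other invertible classes (Corollary \ref{higman}). We also prove purity for the number of absolutely indecomposable orbits (Theorem \ref{kac}), which contains Kac's conjecture as a special case.

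Section \ref{s1} compares the weights of a variety with those of its quotient by a torus. In section \ref{s2} we group the terms of (\ref{cf}) according to a finite poset of \emph{layers} of a maximal torus, much as \cite{mn} groups them into subtypes, and we reduce the problem to the layers of dimension zero. Section \ref{s3} contains the key step, a purity theorem for the fixed points of a Borel subgroup. In section \ref{s4} we descend to $G$, and section \ref{s5} gives the applications.

Several ingredients are borrowed. The twist by a generic character goes back to \cite{cbv,hlv}. Davison \cite{dav} derived Kac's conjecture from the purity of a stack of pairs stratified by Jordan type, and Springer theory is applied to such stacks in \cite{dgt,jy}. Our use of Proposition \ref{torus} is modelled on the depth argument of Atiyah \cite[Lecture 7]{at}. The sum over subtori in section \ref{s2} is a numerical analogue of the integrality theorems of \cite{bdikp,hen}, which we do not use.

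\medskip
\noindent{\bf Conventions and notation.} We denote by $p$ the characteristic of $k$ and by $F$ the Frobenius map. Varieties are reduced and quasiprojective, and we identify them with their sets of $\kb$-points. Stabilizers and fixed loci carry the reduced structure. By $H^j_c$ we mean geometric $\Ql$-cohomology with compact support, and we fix an isomorphism $\Ql\simeq\mathbb C$. For weights and perverse sheaves we refer to \cite{de,bbd}.

For quotient stacks we use the formalism, the weight bounds and the trace formula of \cite{lo,sun}; their compactly supported cohomology is bounded above but not below. Points of stacks are counted with the usual weights:
\begin{equation}\label{stack}
\#[Z/A](k_r)=\frac1{|A/A^\circ|}\sum_{a\in A/A^\circ}\frac{|Z^{aF^r}|}{|(A^\circ)^{aF^r}|}.
\end{equation}
By the trace formula this is an absolutely convergent sum $\sum\pm\beta^r$. Such a sum is determined, up to cancellation of terms, by its values for large $r$.

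A sequence is \emph{pure} if its $r$-th term is a finite sum $\sum_j(-1)^j\sum_i\alpha_{ji}^r$, where the $\alpha_{ji}$ are algebraic numbers all of whose conjugates have absolute value $q^{j/2}$. A \emph{constituent of degree $j$} of a complex is a composition factor of its $j$-th perverse cohomology sheaf. It is \emph{punctual} if its support is finite.

\section{Weights of quotients by a torus}\label{s1}

Let $Z$ be a variety or a quotient stack, and let $\E$ be a local system on $Z$ with finite monodromy, both defined over some finite field. The weights of $H^j_c(Z,\E)$ are at most $j$. Since weights do not change under finite extensions of the ground field, we make such extensions freely in this section.

\begin{defn}
The \emph{defect} $\delta(Z,\E)$ is the supremum of $j-w$, for $j\in\Z$ and $w$ a weight of $H^j_c(Z,\E)$. We write $\delta(Z)$ if $\E$ is trivial. Thus $Z$ is pure if and only if $\delta(Z)\le0$.
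\end{defn}

The defect is at most the maximum of the defects of the strata of a finite stratification. It is additive on products, and it does not change when we pull back to a bundle of affine spaces.

\begin{lem}\label{basic}
Let $Z$ be a variety.
\begin{enumerate}
\item $\delta(Z,\E)\le\dim Z$.
\item If $Z$ is pure and a linear algebraic group $A$ acts on $Z$, then $[Z/A]$ is pure.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After passing to a finite \'etale cover we may assume that $\E$ is trivial. By \cite[3.3.8]{de}, the weights of $H^j_c(Z)$ are at least $0$ and at least $2(j-\dim Z)$. Hence they are at least $j-\dim Z$.

(2) The cohomology of $[Z/A]$ is a direct summand of that of $[Z/A^\circ]$. The latter is the abutment of a spectral sequence with terms $H^a_c(BA^\circ)\otimes H^b_c(Z)$, and the classifying stack $BA^\circ$ is pure.
\end{proof}

\begin{prop}\label{torus}
Let a torus $T$ act on a variety $Z$, and let $\E$ be a local system with finite monodromy on $[Z/T]$. Then
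$$
\delta(Z,\E)\le\delta([Z/T],\E)+\dim T,
$$
with equality if $H^*_c([Z/T],\E)$ has finite total dimension.
\end{prop}

\begin{proof}
The map $Z\to[Z/T]$ is a composition of $\dim T$ torsors under $\mathbb G_m$. Let $Y'\to Y$ be one of them. It is the complement of the zero section in a line bundle, so we have an exact sequence, with coefficients in $\E$,
$$
H^{j-2}_c(Y)(-1)\longrightarrow H^j_c(Y)\longrightarrow H^{j+1}_c(Y')\longrightarrow H^{j-1}_c(Y)(-1).
$$
With $\delta=\delta(Y,\E)$, this gives $\delta(Y',\E)\le\delta+1$.

If $H^*_c(Y)$ has finite dimension, so has $H^*_c(Y')$. If moreover $H^*_c(Y)\ne0$, there is a \emph{least} $j$ such that the weight $j-\delta$ occurs in $H^j_c(Y)$. By minimality this weight does not occur in $H^{j-2}_c(Y)(-1)$. Therefore it occurs in $H^{j+1}_c(Y')$, and $\delta(Y',\E)=\delta+1$. Both statements follow by induction.
\end{proof}

\section{Layers of a maximal torus with respect to an action}\label{s2}

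We work in a slightly more general setting. Disconnected groups are needed in the proof, and the automorphism $\tau$ will be used for linear codes.

\begin{defn}
A \emph{triple} $(G,X,\tau)$ consists of a linear algebraic group $G$ with $G^\circ$ reductive, a $G$-variety $X$, and an automorphism $\tau$ of $X$ of finite order commuting with $G$, all defined over $k$. We put
$$
X_g:=\{x\in X\mid\tau gx=x\},\qquad I:=\{(g,x)\in G^\circ\times X\mid x\in X_g\},
$$
and $b_r:=\#[I/G](k_r)$, where $G$ acts on $G^\circ$ by conjugation. The triple is \emph{admissible} if $p$ is good for $G^\circ$ and $X_g$ is pure for all $g\in G^\circ$.
\end{defn}

If $G$ is connected, $b_r$ is the number of $\tau$-stable orbits of $G(k_r)$ on $X(k_r)$. For $\tau=1$ we recover (\ref{cf}).

Fix a maximal torus and a Borel subgroup $T\subseteq B\subseteq G^\circ$, both defined over $k$. Let $W=N_G(T)/T$, let $\pi\colon T\to Q:=T/W$ be the quotient map, and let $\eta\colon G^\circ\to Q$ be the morphism that sends an element to the class of its semisimple part.

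Put $\Phi_r:=WF^r$. Once we lift $w$ to $N_G(T)$, each $\phi=wF^r\in\Phi_r$ is the Frobenius map of a $k_r$-form of the triple. By Lang's theorem, the choice of the lift affects none of the numbers below. For $t\in T^\phi$, write $C_t=C_G(t)^\circ$ and
$$
\kappa_\phi(t):=\frac1{|C_t^\phi|}\sum_{u\in C_t^\phi\ \mathrm{unipotent}}|X_{tu}^\phi|.
$$
For $y\in Q(k_r)$, let $\kappa(y)$ be the number of $k_r$-points of the fibre over $y$ of the map $f\colon[I/G]\to Q$ induced by $\eta$. The sum of all values of $\kappa$ is $b_r$. On functions, $\pi_*$ and $\eta_*$ denote summation over the fibres.

\begin{lem}\label{fibres}
$\kappa=|W|^{-1}\sum_{\phi\in\Phi_r}\pi_*\kappa_\phi$.
\end{lem}

\begin{proof}
Let $t\in\pi^{-1}(y)$. By the Jordan decomposition, the groupoid of $\kb$-points of $f^{-1}(y)$ is that of the pairs $(u,x)$, with $u\in C_t$ unipotent and $x\in X_{tu}$, modulo $C_G(t)$. Every component of $C_G(t)$ meets $N_G(T)$. Hence, by (\ref{stack}), $\kappa(y)$ is the average of $\kappa_\phi(t)$ over the $\phi\in\Phi_r$ that fix $t$. Finally, there are exactly $|W|$ pairs $(t,\phi)$ with $\pi(t)=y$ and $\phi(t)=t$.
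\end{proof}

Write $\tau=\tau_s\tau_u$, where $\tau_s$, $\tau_u$ are powers of $\tau$, the first of order prime to $p$ and the second of $p$-power order. The diagonalizable group $T\times\langle\tau_s\rangle$ has only finitely many stabilizers on $X$. Hence the following choice is possible.

\begin{defn}
We fix a finite set of cosets of subtori of $T$, called \emph{layers}, with the following properties. It contains $T$, it is stable under $W$ and $F$, and it contains the connected components of the intersection of any two layers. It also contains the components of the kernels of the roots, of the groups $T^w$ for $w\in W$, and of the sets $\{t\mid\tau_stx=x\}$ for $x\in X$.

For a layer $\La$, we denote by $S_\La$ the subtorus of which $\La$ is a coset, and by $\La^0$ the complement in $\La$ of all smaller layers.
\end{defn}

The sets $\La^0$ stratify $T$. For $t\in\La^0$, the group $C_t$, the variety $X^{\tau_st}$ and the stabilizer of $t$ in $W$ depend only on $\La$; we write $C_\La=C_t$. The torus $S_\La$ is central in $C_\La$ and acts trivially on $X^{\tau_st}$. The Jordan decomposition in $G\times\langle\tau\rangle$ gives
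\begin{equation}\label{jordan}
X_{tu}=(X^{\tau_st})^{\tau_uu},\qquad\mbox{for }u\in C_\La\mbox{ unipotent}.
\end{equation}
Therefore $X_{tu}$ is independent of $t\in\La^0$, and $S_\La$ acts trivially on it.

In particular, $\kappa_\phi$ is constant on each $(\La^0)^\phi$. For a $\phi$-stable layer $\La$, let $\nu_{\La,\phi}$ be the characteristic function of $\La^\phi$ divided by $|\La^\phi|$. By M\"obius inversion in the poset of $\phi$-stable layers,
\begin{equation}\label{expansion}
\kappa_\phi=\sum_{\La=\phi(\La)}c_\phi(\La)\,\nu_{\La,\phi}.
\end{equation}

For the rest of this section we take $r$ so large that $(\La^0)^\phi\ne\emptyset$ for all $\phi\in\Phi_r$ and all $\phi$-stable layers $\La$. Then the coefficients in (\ref{expansion}) are unique, and $c_\phi(\La)$ is determined by the values of $\kappa_\phi$ on the strata of the layers that contain $\La$. By uniqueness, enlarging the set of layers does not change (\ref{expansion}) for large $r$. We need a similar uniqueness on $Q$.

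\begin{lem}\label{indep}
Let $\La_1$ be a layer. Suppose that a linear combination of pairwise distinct functions $\pi_*\nu_{\La,\phi}$ vanishes on $\pi(\La^0)\cap Q(k_r)$ for all layers $\La\supseteq\La_1$. Then the functions with $\La\supseteq\La_1$ have coefficient zero. In particular, the distinct functions $\pi_*\nu_{\La,\phi}$ are linearly independent.
\end{lem}

\begin{proof}
Suppose not. Choose $\pi_*\nu_{\La,\phi}$ with nonzero coefficient, with $\La\supseteq\La_1$ and $\dim\La$ maximal, and take $t\in(\La^0)^\phi$. Consider any function that has a nonzero coefficient and does not vanish at $\pi(t)$. After conjugating by $W$, we can write it as $\pi_*\nu_{\La',\phi'}$ with $t\in(\La')^{\phi'}$. Then $\La'\supseteq\La$, so that $\La'=\La$. The element $\phi'\phi^{-1}\in W$ fixes $t$, and hence it fixes $\La$ pointwise. Thus this function is $\pi_*\nu_{\La,\phi}$. It follows that the combination does not vanish at $\pi(t)$, a contradiction.
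\end{proof}

For a subtorus $S\subseteq T$, with normalizer $W_S$ in $W$, we define
$$
a_r(S):=\frac1{|W_S|}\sum_{\phi\in\Phi_r}\ \sum_{\La=\phi(\La),\ S_\La=S}c_\phi(\La).
$$
The values of each $\nu_{\La,\phi}$ add up to $1$. Hence Lemma \ref{fibres} and (\ref{expansion}) give
\begin{equation}\label{sum}
b_r=\sum_Sa_r(S),
\end{equation}
where $S$ runs over representatives of the $W$-classes of the tori $S_\La$. We finish this section by showing that every term of (\ref{sum}) is the term $S=1$ of another triple.

\begin{prop}\label{reduction}
Let $(G,X,\tau)$ be admissible, and let $e\ge1$ be minimal such that $F^e(S)$ is $W$-conjugate to $S$. Then $a_r(S)=0$ if $e\nmid r$. The triple
$$
(G',X',\tau):=(N_G(S)/S,\,X^S,\,\tau)
$$
has a form over $k_e$ which is admissible and satisfies $a'_r(1)=a_{er}(S)$ for large $r$.
\end{prop}

\begin{proof}
If $e\nmid r$, no element of $\Phi_r$ stabilizes $S$, so $a_r(S)=0$.

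Let $L=C_{G^\circ}(S)$, and choose $\phi_0\in\Phi_e$ that stabilizes $S$. After multiplying it by an element of the Weyl group of $L$, we may assume that it also stabilizes $B\cap L$. We take $\phi_0$ as the Frobenius map of the new triple. Then $(G')^\circ=L/S$, $T'=T/S$ and $W'=W_S$, and $\Phi'_r$ is the set of elements of $\Phi_{er}$ that stabilize $S$.

The prime $p$ is good for $L/S$. Every element of $L/S$ is conjugate to some $tuS$, with $t\in T$ and $u\in C_L(t)^\circ$ unipotent. After replacing $t$ by a general element of $tS$, we have $t\in\La^0$ with $S_\La\supseteq S$. Then $S$ acts trivially on $X_{tu}$, so that $X'_{tuS}=X_{tu}$ is pure. Thus the new triple is admissible.

Enlarge the set of layers of $T$ so that it contains the inverse images of the layers of $T'$. Let $\phi\in\Phi'_r$. The function
$$
t\longmapsto|S^\phi|^{-1}\kappa'_\phi(tS)
$$
on $T^\phi$ has an expansion like (\ref{expansion}), in which the inverse image of $\La'$ has coefficient $c'_\phi(\La')$. If $t\in\La^0$ and $S_\La\supseteq S$, then $C_t\subseteq L$, $C'_{tS}=C_t/S$ and $X'_{tuS}=X_{tu}$. Hence this function agrees with $\kappa_\phi$ at $t$. Therefore the two expansions have the same coefficients at all layers with $S_\La\supseteq S$. Summing over those with $S_\La=S$, we get $a_{er}(S)=a'_r(1)$.
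\end{proof}

\section{Fixed points of a Borel subgroup}\label{s3}

Let $U$ be the unipotent radical of $B$. Consider
$$
I_B:=\{(b,x)\in B\times X\mid x\in X_b\},\qquad K_B:=Rf_{B!}\Ql,
$$
where $f_B\colon[I_B/B]\to T$ is induced by $B\to B/U=T$. This section is devoted to the following result.

\begin{thm}\label{borel}
{\rm(1)} Over $\kb$, every constituent of $K_B$ is the constant perverse sheaf on a layer. The number of constituents of degree $j$ is bounded by a polynomial in $|j|$, and only finitely many constituents are punctual.

{\rm(2)} If the triple is admissible, the punctual constituents of degree $j$ have weight $j$.
\end{thm}

The proof compares two stratifications of $I_B$. The first comes from $X$, and gives the finiteness required in Proposition \ref{torus}. The second comes from $T$, and bounds the defect.

\begin{proof}[Proof of Theorem \ref{borel}\,(1)]
For $x\in X$, the set $B(x)=\{b\in B\mid x\in X_b\}$ is either empty or a coset of the stabilizer $B_x$. Let $D(x)$ be its image in $T$; it depends only on the $B$-orbit of $x$.

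Suppose that $b\in B(x)$ maps to $t\in\La^0$. After conjugating by $U$, we have $b=tu$ with $u\in U\cap C_\La$. Then $S_\La$ fixes $x$, so that $\La\subseteq D(x)$. Hence the connected components of $D(x)$ are layers, and there are finitely many possibilities for $D(x)$. Each condition $t\in D(x)$ is constructible in $x$. Thus $X$ has a finite stratification by $B$-stable subvarieties $Z$ on which $D(x)=D$ is constant. By the long exact sequence of perverse cohomology, it suffices to prove the statement for the part $I_Z$ of $I_B$ that lies over one stratum $Z$.

Let $h\colon[I_Z/B]\to D\times[Z/B]$ be the natural map. It is representable, so only finitely many of the sheaves $R^ih_!\Ql$ are nonzero. Let $\mathcal F$ be the restriction of one of them to $\La\times[Z/B]$, where $\La$ is a component of $D$.

The group $B_x^\circ$ is the semidirect product of a connected unipotent group and a torus that maps isomorphically onto $S_\La$. Hence each component of $B(x)$ over $\La$ is the product of $\La$ and an affine space, and $\mathcal F$ is constant on every fibre of the projection $\rho\colon\La\times[Z/B]\to[Z/B]$. With $d=\dim\La$ and $\mathcal G=R^{2d}\rho_!\mathcal F(d)$, the adjunction map $\mathcal F\to\rho^*\mathcal G$ is therefore an isomorphism, as one checks on the fibres. Consequently, the contribution of $Z$ to $K_B$ is a finite iterated extension of shifts of constant complexes
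$$
(\Ql)_\La\otimes R\Gamma_c([Z/B],\mathcal G).
$$

Up to a shift and a twist, we can replace $[Z/B]$ by $[Z/T]$. The dimension of $H^j_c([Z/T],\mathcal G)$ grows at most polynomially in $|j|$, by the Leray spectral sequence over $BT$. If $\dim\La=0$, then $T$ acts on $Z$ with finite stabilizers, and this cohomology has finite total dimension.
\end{proof}

We shall use Springer's purity theorem \cite{sp,spa2}: if $u$ is a unipotent element of a connected reductive group in good characteristic, the variety $\mathcal B_u$ of Borel subgroups containing $u$ is pure. Recall also that such a group has finitely many unipotent classes, and that a prime which is good for $G^\circ$ is good for the groups $C_\La$.

\begin{prop}\label{defect}
Let the triple be admissible, and let $\E$ be a local system with finite monodromy on $T$, pulled back to $I_B$. Then $\delta(I_B,\E)\le\dim T$.
\end{prop}

\begin{proof}
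It suffices to bound the defect of the part $I_\La$ of $I_B$ that lies over one stratum $\La^0$. Put $U_\La=U\cap C_\La$ and
$$
J=\{(u,x)\in U_\La\times X\mid x\in X_{tu}\}.
$$
By (\ref{jordan}), $J$ does not depend on $t\in\La^0$. Consider the map
$$
U\times^{U_\La}(\La^0\times U_\La)\longrightarrow\La^0U,\qquad(v,t,u)\longmapsto vtuv^{-1}.
$$
It is bijective by the Jordan decomposition. It is \'etale because $\operatorname{Ad}(tu)-1$ is invertible on $\operatorname{Lie}U/\operatorname{Lie}U_\La$. Hence $I_\La\simeq U\times^{U_\La}(\La^0\times J)$, and Lemma \ref{basic}\,(1) gives
\begin{equation}\label{one}
\delta(I_\La,\E)=\delta(\La^0,\E)+\delta(J)\le\dim\La+\delta(J).
\end{equation}

The torus $S_\La$ acts trivially on $J$. Let $M=C_\La/S_\La$, with Borel subgroup $B_M=(T/S_\La)U_\La$. The stack $[J/B_M]$ is the quotient by $M$ of the variety of triples $(u,B',x)$, where $B'$ is a Borel subgroup of $C_\La$, $u\in B'$ is unipotent and $x\in X_{tu}$. We stratify it by the conjugacy class of $u$. Up to universal homeomorphism, the strata are the stacks
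$$
[(\mathcal B_u\times X_{tu})/C_M(u)].
$$
These are pure, by admissibility, Springer's theorem and Lemma \ref{basic}\,(2). Thus $[J/B_M]$ is pure, and so is $[J/(T/S_\La)]$, which is a bundle of affine spaces over it. By Proposition \ref{torus}, $\delta(J)\le\dim T-\dim\La$. Together with (\ref{one}), this proves the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{borel}\,(2)]
After a finite extension of $k$, choose a rank one Kummer local system $\E$ of finite order on $T$ that is geometrically nontrivial on every $S_\La\ne1$. Then $H^*_c(\La,\E)=0$ for all layers of positive dimension.

By part (1), the functor $R\Gamma_c(T,-\otimes\E)$ kills all constituents of $K_B$ except the punctual ones. It sends each of these to a nonzero space of the same weight, placed in degree $0$. Therefore $H^*_c([I_B/B],\E)$ has finite total dimension, and the weights of $H^j_c([I_B/B],\E)$ are those of the punctual constituents of degree $j$.

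Now $[I_B/T]\to[I_B/B]$ is a bundle of affine spaces, so the case of equality in Proposition \ref{torus} applies. With Proposition \ref{defect} we obtain
$$
\delta([I_B/B],\E)=\delta([I_B/T],\E)=\delta(I_B,\E)-\dim T\le0.
$$
Hence all weights of $H^j_c([I_B/B],\E)$ are equal to $j$.
\end{proof}

\section{Purity of the number of orbits}\label{s4}

We first identify the coefficients of the zero-dimensional layers in (\ref{expansion}).

\begin{prop}\label{atoms}
Let the triple be admissible, and let $\Sigma$ be a set of zero-dimensional layers, stable under $W$ and $F$. Then
$$
\frac1{|W|}\sum_{\phi\in\Phi_r}\ \sum_{\La\in\Sigma,\ \La=\phi(\La)}c_\phi(\La)
$$
agrees with a pure sequence for large $r$. In particular, so does $a_r(1)$.
\end{prop}

\begin{proof}
The function $\kappa$ is the trace function of the complex $K=Rf_!\Ql$ on $Q$. The Grothendieck--Springer map $[B/B]\to[G^\circ/G^\circ]$ is a proper, surjective and generically finite map of smooth stacks. Hence $\Ql$ is a direct summand of the direct image of $\Ql$. The same holds for its base change $[I_B/B]\to[I/G^\circ]$, and for the finite \'etale map $[I/G^\circ]\to[I/G]$. Thus $K$ is a direct summand of $\pi_*K_B$.

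Since $\pi$ is finite, $\pi_*$ is exact on perverse sheaves. For a layer $\La$, the perverse sheaf $A_\La=\pi_*(\Ql)_\La[\dim\La]$ is the intermediate extension of its restriction to a dense open subset of $\pi(\La^0)$. The fibres of $\pi$ on $\La^0$ are the orbits of the normalizer $W_\La$ of $\La$, which acts on $\La^0$ through a free action of a quotient group. Therefore $A_\La$ is geometrically semisimple, its simple summands have support $\pi(\La)$, and its endomorphism algebra is spanned by $W_\La$. By Theorem \ref{borel}, the constituents of $K$ are of two kinds.

(a) There are finitely many punctual constituents. They are supported on the images of the zero-dimensional layers, and those of degree $j$ have weight $j$.

(b) Every other constituent is geometrically a sum of simple summands $A$ of sheaves $A_\La$ with $\dim\La>0$. Only those $A$ that are stable under $F^r$ contribute to the trace function. For such an $A$, some element of $\Phi_r$ stabilizes $\La$. Extend an isomorphism $(F^r)^*A\to A$ by zero to a map $(F^r)^*A_\La\to A_\La$. This map is a linear combination of the maps induced by the $\phi\in\Phi_r$ that stabilize $\La$, and the trace function of the map induced by $\phi$ is a multiple of $\pi_*\nu_{\La,\phi}$. Hence these constituents have their trace functions in the span of the $\pi_*\nu_{\La,\phi}$ with $\dim\La>0$.

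The function $\kappa$ is the alternating sum of the trace functions of all constituents. This sum converges absolutely, because the degrees are bounded above, the constituents of degree $j$ have weight at most $j$, and their number grows polynomially. We compare it with the expression for $\kappa$ given by Lemma \ref{fibres} and (\ref{expansion}). By Lemma \ref{indep}, the terms with $\dim\La=0$ add up to the contribution of the constituents in (a). The number in the statement is therefore
$$
\sum_j(-1)^j\operatorname{tr}(F^r\mid P^j),
$$
where $P^j$ is the direct sum of the spaces of geometric sections of the punctual constituents of degree $j$ supported on $\pi(\Sigma)$. By (a), this is a pure sequence.
\end{proof}

We can now prove the main result, which contains (\ref{zeta}).

\begin{thm}\label{main}
For every admissible triple the sequence $b_r$ is pure.

In particular, let a connected reductive group $G$ act on a variety $X$ over $k$, with $p$ good for $G$. If $X^g$ is pure for all $g\in G(\kb)$, then the sequence $|G(k_r)\backslash X(k_r)|$ is pure.
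\end{thm}

\begin{proof}
The map $F$ permutes the classes of tori in (\ref{sum}), and $a_r(F(S))=a_r(S)$. By Proposition \ref{reduction}, for large $r$ an orbit of $e$ classes contributes $e\,a'_{r/e}(1)$ if $e\mid r$, and $0$ otherwise. By Proposition \ref{atoms}, $a'_r(1)$ agrees for large $r$ with a pure sequence relative to $q^e$. Replace each number $\alpha$ that occurs in this sequence by all its $e$-th roots, with the same sign. We obtain a pure sequence relative to $q$, which is the contribution of the orbit.

Thus $b_r$ agrees with a pure sequence for large $r$. Since $b_r$ is an absolutely convergent sum $\sum\pm\beta^r$, the two sequences agree for all $r\ge1$.
\end{proof}

The term of the layer $\{1\}$ has a meaning of its own. We say that a geometric orbit is \emph{absolutely indecomposable} if the stabilizers $G_x$ of its points contain no nontrivial torus.

\begin{thm}\label{kac}
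Let $(G,X,1)$ be admissible, with $G$ connected. Suppose that all groups $G_x/G_x^\circ$ have order prime to $p$. Then the numbers $i_r$ of absolutely indecomposable orbits in $X(\kb)$ that are stable under $F^r$ form a pure sequence.
\end{thm}

\begin{proof}
Let $r$ be large, and let $x$ run over representatives of $G(k_r)\backslash X(k_r)$. Then
$$
\kappa=\sum_x|G_x(k_r)|^{-1}\,\eta_*1_{G_x(k_r)}.
$$
Define $\kappa^\circ$ by the same formula, with $1_{G_x^\circ(k_r)}$ in place of $1_{G_x(k_r)}$.

Suppose that $g\in G_x$ and $\eta(g)\in\pi(\La^0)$, where the layer $\La$ contains $1$. After conjugation, the semisimple part of $g$ lies in $\La^0$. Then the torus $\La$ fixes $x$, so this semisimple part lies in $G_x^\circ$. The unipotent part lies in $G_x^\circ$ by hypothesis. Hence $\kappa=\kappa^\circ$ on $\pi(\La^0)$.

By Steinberg's theorems \cite[14.14, 15.1]{st}, applied to the reductive quotient, a connected group $C$ over $k_r$ has $q^{r(\dim C-\operatorname{rk}C)}$ rational unipotent elements and $q^{r(\dim C-c)}$ rational maximal tori, where $c$ is the dimension of a Cartan subgroup. We apply this to the connected centralizers of the semisimple elements of $G_x^\circ$, which all have the same rank and the same $c$. We find that $\eta_*1_{G_x^\circ(k_r)}$ is a multiple of $\sum_S\eta_*1_{S(k_r)}$, where $S$ runs over the rational maximal tori of $G_x^\circ$.

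Each such $S$ is the connected stabilizer of $x$ in a rational maximal torus of $G$. So $\eta_*1_{S(k_r)}$ is a multiple of some $\pi_*\nu_{\La,\phi}$, with $\La$ conjugate to $S$. Therefore, when we expand $\kappa^\circ$ in these functions, the coefficient of the point mass at $\pi(1)$ is
$$
\sum_{x:\ G_x^\circ\ \mathrm{unipotent}}\frac{|G_x^\circ(k_r)|}{|G_x(k_r)|},
$$
which equals $i_r$ by Lang's theorem. By Lemma \ref{indep}, this is also the coefficient in $\kappa$. By Proposition \ref{atoms}, $i_r$ agrees with a pure sequence for large $r$.

Finally, $|G(k_r)|\,i_r=\sum_dq^{dr}|Y_d(k_r)|$ for all $r$, where $Y_d$ is the constructible set of points whose connected stabilizer is unipotent of dimension $d$. The right side is a finite sum $\sum\pm\beta^r$, so the agreement holds for all $r$.
\end{proof}

Let $X$ be the space of representations of a quiver with dimension vector $(d_v)$, and let $G=(\prod_v\GL_{d_v})/\mathbb G_m$. The stabilizers are connected, and $i_r$ is the value at $q^r$ of Kac's polynomial. All powers of $q$ have even weight, so Theorem \ref{kac} says that this polynomial has nonnegative coefficients. This is the theorem of \cite{hlv}.

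\section{Positivity for linear actions and for multisets}\label{s5}

\begin{cor}\label{tate}
Let $(G,X,\tau)$ be a triple such that $p$ is good for $G^\circ$ and every $X_g$, $g\in G^\circ$, is stratified by affine spaces. Then there are an integer $m$ and characters $\chi_0,\dots,\chi_d$ of complex representations of $\Z/m\Z$, possibly reducible or zero, such that
$$
b_r=\sum_{i=0}^d\chi_i(r)\,q^{ir},\qquad\mbox{for all }r\ge1.
$$
In particular, for $m\mid r$ the number $b_r$ is a polynomial in $q^r$ with nonnegative integer coefficients.
\end{cor}

\begin{proof}
The triple is admissible. For a layer $\La$, let $J_\La$ be the variety of pairs $(u,x)$ with $u\in C_\La$ unipotent and $x\in X_{tu}$, where $t\in\La^0$. By Lemma \ref{fibres}, $b_r$ is the alternating trace of $F^r$ on the $W$-invariants of
$$
\bigoplus_\La H^*_c(\La^0)\otimes H^*_c([J_\La/C_\La]).
$$
The cohomology of $\La^0$ is obtained from that of tori by excision, and $[J_\La/C_\La]$ is stratified by quotients of the varieties $X_{tu}$. Hence every eigenvalue of $F$ is a root of unity times a power of $q$. In particular, every eigenvalue has even weight.

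By Theorem \ref{main}, only finitely many eigenvalues survive cancellation, and all of these have positive multiplicity. No negative power of $q$ can survive, because $|G/G^\circ|\,b_r$ is an integer for all $r$.
\end{proof}

For $\tau=1$, the corollary applies whenever $X$ is a product of representations of $G$ and of partial flag varieties of representations of $G$. Indeed, the variety of flags of a given type that are stable under a linear automorphism is stratified by affine spaces \cite{spa1,sh}. For products of general linear groups it applies in every characteristic.

To let $p$ vary, we recall Higman's theorem \cite{hi,vl}. Let $G$ be a product of general linear groups, let $V$ be a representation of $G$ defined over $\mathbb Q$, and let $X$ be either $V$ or the variety of subspaces of $V$ of a given dimension. Then there are an integer $m$ and rational numbers $c_i(a)$, for $a\in(\Z/m\Z)^*$, such that
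$$
|G(\mathbb F_q)\backslash X(\mathbb F_q)|=\sum_ic_i(a)\,q^i,\qquad\mbox{for all prime powers }q\equiv a\pmod m.
$$

\begin{cor}\label{higman}
All $c_i(a)$ are integers, and $|c_i(a)|\le c_i(1)$. In particular, $c_i(1)\ge0$ for all $i$.
\end{cor}

\begin{proof}
Take a large prime $p\equiv a\pmod m$ and apply Corollary \ref{tate} over $\mathbb F_p$. Comparing the two formulas, we get $c_i(a^r)=\chi_i(r)$ for all $r$. Thus the rational number $c_i(a)$ is a sum of $\chi_i(0)=c_i(1)$ roots of unity.
\end{proof}

Let $E,E_1,\dots,E_s$ be vector spaces, each with its general linear group. Corollary \ref{higman} covers the following problems.
\begin{enumerate}
\item Tensors of any format, with $X=E_1\otimes\cdots\otimes E_s$.
\item Algebras of any dimension, with $X=E^*\otimes E^*\otimes E$.
\item Hypersurfaces and linear systems of degree $n$ in $\PP^N$, which are subspaces of $\operatorname{Sym}^nE$. For $N=1$ this includes the numbers $\overline t_1(n)$.
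\item For odd $p$, groups of order $p^n$ whose Frattini subgroup is central and elementary abelian. These are classified by the subspaces of $E\oplus\bigwedge^2E$ \cite{hi}.
\end{enumerate}

For multisets in arbitrary dimension we obtain two further results.

\begin{cor}\label{multisets}
Let $N,n\ge1$.

{\rm(1)} The number of $k$-rational $n$-multisets of $\PP^N$, up to the action of $\PGL_{N+1}(\kb)$, is given for all $q$ by a single polynomial in $q$ with nonnegative integer coefficients.

{\rm(2)} For each $k$ there is an $m$ such that, for $m\mid r$, the number of $\PGL_{N+1}(k_r)$-orbits of $n$-multisets of points of $\PP^N(k_r)$ is a polynomial in $q^r$ with nonnegative rational coefficients.
\end{cor}

The orbits in (2) are the isometry classes of linear codes over $k_r$ of length $n$ and dimension at most $N+1$, with no identically zero coordinate.

\begin{proof}
Let $X=(\PP^N)^n$.

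(1) Take $G=\GL_{N+1}\times S_n$ and $\tau=1$. The stabilizer in $\GL_{N+1}$ of a point of $X$ is the unit group of an algebra, so it is connected. By (\ref{stack}) and Lang's theorem, $b_1$ is the average over $\gamma\in S_n$ of the number of geometric $\GL_{N+1}$-orbits that are stable under $\gamma F$. This average is the number of $F$-stable geometric classes of $n$-multisets. Each such class contains a rational multiset, again by Lang's theorem.

The number of fixed points of $g\in\GL_{N+1}(k)$ on $X^{\gamma F}$ is a polynomial in $q$ that depends only on $\gamma$, on the degrees of the eigenvalues of $g$ and on the sizes of their Jordan blocks. The number of elements $g$ with given data is also a polynomial in $q$. Hence $b_1$ is a rational function of $q$. By Corollary \ref{tate}, it agrees with a polynomial with nonnegative integer coefficients for infinitely many $q$, and therefore for all $q$.

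(2) Take $G=\GL_{N+1}$. The number in question is the average over $\tau\in S_n$ of the numbers $b_r$ of the triples $(G,X,\tau)$. If $\tau$ has cycles of lengths $l_1,\dots,l_s$, then $X_g\simeq\prod_i(\PP^N)^{g^{l_i}}$. This is a disjoint union of products of projective spaces, so Corollary \ref{tate} applies.
\end{proof}

We end with some remarks on the limits of Theorem \ref{main}. The group must be reductive: the action $(x,y)\mapsto(x,y+tx)$ of $\mathbb G_a$ on $\mathbb A^2$ has $2q-1$ orbits.

Moreover, the hypothesis on the fixed loci cannot be replaced by the assumption that $X$ is smooth and projective. Let $p\ge5$, and let the form $h$ define five rational lines of $\PP^2$, no three of them concurrent. Let $X$ be the variety of triples $(s,L,[y:z])$, where $s\in\PP^2$, $L\in\PP^1$, $y\in\mathfrak{sl}_2\otimes\mathcal O(5)_s$ and $z$ is a scalar, such that $y$ acts on the line $L$ as $zh(s)$. This is a $\PP^1$-bundle over $\PP^2\times\PP^1$. The group $\PGL_2(k)$ has two orbits over a rational point $s$ if $h(s)\ne0$, and three if $h(s)=0$. The total number of orbits is $2q^2+7q-3$.

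Finally, Corollary \ref{multisets} does not cover the numbers $\overline t_N(n)$ themselves, which count rational multisets under $\PGL_{N+1}(k)$. For $N\ge2$ we do not know whether their coefficients are nonnegative on the class $q\equiv1$.

\end{document}
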